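\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks]{hyperref}
\setlist[enumerate]{label=(\arabic*),font=\upshape}
\algrenewcommand\algorithmicrequire{\textbf{Input:}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Mn}{M$^\natural$}
\newcommand{\kmax}{k_{\max}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\poly}{poly}

\title{Sampling and Counting in Matroid Intersection\\ under Common Independence Oracle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the intersection of two matroids when the only permitted query asks whether a set is independent in both.
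Work on such restricted oracles has concentrated on optimization, while the recent approximation schemes for counting common bases query the two matroids separately.

We prove that the single-site Glauber dynamics on the common independent sets of any two matroids mixes in polynomial time.
This extends the Jerrum--Sinclair theorem from bipartite matchings to matroid intersection, and gives an FPRAS that uses only the common independence oracle.
The result holds for the sum of two \Mn-concave functions accessed through an oracle for the sum, at a cost polynomial in the size $n$ of the ground set and the largest activity $\lambda$.
We show that every algorithm in this model needs $\lambda^{\Omega(1)}$ queries.
We also show that maximizing the sum exactly needs $\Omega(2^{n/2})$ queries, although this takes polynomial time when the two functions can be evaluated separately.
\end{abstract}

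\section{Introduction}\label{sec:intro}

Matroid intersection is a common framework for bipartite matchings, branchings, and many other combinatorial objects.
One can optimize over the common independent sets of two matroids in polynomial time~\cite{edmonds}, and Murota~\cite{murota96,murota} extended this to the sum of two valuated matroids or \Mn-concave functions.
These algorithms examine the two constituents one at a time.

B\'erczi, Kir\'aly, Yamaguchi, and Yokoi~\cite{bkyy} asked what remains possible when only the combined structure is visible.
They solved weighted matroid intersection under the \emph{rank sum oracle}.
Under the \emph{minimum rank oracle}, B\'ar\'asz et al.~\cite{barasz} solved the unweighted problem, and Oki~\cite{oki} recently solved the weighted one.
Each of these two oracles can simulate the \emph{common independence oracle}, which only tests membership in the intersection, and neither can be simulated by it~\cite{bkyy}.

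Counting and sampling have developed separately from this line of work.
Jerrum and Sinclair~\cite{js} proved that a local Markov chain on the matchings of a graph mixes rapidly.
Jerrum, Sinclair, and Vigoda~\cite{jsv} then handled bipartite perfect matchings by reweighting near-perfect matchings according to their uncovered vertices.
Anari, Liu, Oveis Gharan, and Vinzant~\cite{alov} proved rapid mixing for the bases of one matroid.
For two matroids, a fully polynomial randomized approximation scheme (FPRAS) for common bases was obtained only in 2026, by OpenAI~\cite{openai} and by Chen and Liu~\cite{chenliu}.
Both schemes are given an oracle for each matroid.

Two questions arise.
Can one sample and count when only the intersection is visible?
And does tractability under restricted oracles persist when matroids are replaced by valuated matroids?

\subsection{Our Contributions}

Let $V$ be a ground set of size $n$.
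The \emph{Glauber dynamics} on common independent sets picks a uniformly random element and tosses a fair coin.
On heads it deletes the element, and on tails it inserts the element if the resulting set is common independent.
Let $N_k$ be the number of common independent sets of size $k$, and let $\kmax$ be the largest $k$ with $N_k>0$.

\begin{theorem}\label{thm:main}
For any two matroids on $V$, the Glauber dynamics started at $\emptyset$ is within total variation distance $\varepsilon$ of the uniform distribution after $O(n^5(n+\log\frac1\varepsilon))$ steps.
Moreover, the following hold under the common independence oracle.
\begin{enumerate}
\item There is an FPRAS for the number of common independent sets.
\item For $1\le k\le\kmax$, one can approximate $N_k$ within a factor $1\pm\varepsilon$ in time $\poly(n,1/\varepsilon,N_{k-1}/N_k)$.
If $k\le(1-\eta)\kmax$ with $\eta>0$, then $N_{k-1}/N_k\le n^{1/\eta}$.
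\end{enumerate}
\end{theorem}

We derive this from a more general statement.
Call an \Mn-concave function $2^V\to\R\cup\{-\infty\}$ that vanishes at $\emptyset$ a \emph{valuation}.
The \emph{sum oracle} of two valuations $f_1,f_2$ returns $f(S)\coloneqq f_1(S)+f_2(S)$.
It is the common independence oracle when each $f_i$ is the $\{0,-\infty\}$-valued indicator of a matroid, and the rank sum oracle when each $f_i$ is a matroid rank function.
Define
\begin{equation}\label{eq:gibbs}
Z\coloneqq\sum_{S\subseteq V}e^{f(S)},\qquad
\mu(S)\coloneqq\frac{e^{f(S)}}{Z},\qquad
\lambda\coloneqq\max\Bigl\{1,\ \max_{v\in V}e^{f(\{v\})}\Bigr\}.
\end{equation}

\begin{theorem}\label{thm:valuated}
For any two valuations, the Glauber dynamics for $\mu$ has spectral gap at least $1/(72n^5\lambda^4)$.
Moreover, the following hold under the sum oracle.
\begin{enumerate}
\item One can sample from $\mu$ within total variation distance $\varepsilon$, and approximate $Z$ within a factor $1\pm\varepsilon$, in time $\poly(n,\lambda,1/\varepsilon)$.
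\item If $f(\{v\})\le1$ for all $v$, one can find $S$ with $f(S)\ge\max f-\varepsilon n$ in time $e^{O(1/\varepsilon)}\poly(n)$.
\end{enumerate}
\end{theorem}

Our last theorem shows that no algorithm, local or not, can do substantially better.

\begin{theorem}\label{thm:lower}
Let $n=2m$ with $m\ge3$.
Even for finite-valued valuations, a randomized algorithm under the sum oracle needs
\begin{enumerate}
\item $\Omega(2^{n/2})$ queries to find a maximizer of $f$;
\item $\Omega(\lambda_0^{1/192})$ queries to sample from $\mu$ within distance $1/4$, or to approximate $Z$ within a factor $2$, on instances with $\lambda\le\lambda_0\coloneqq e^{24m}$;
\item $\Omega(e^{1/(200\varepsilon)})$ queries for the task of Theorem~\ref{thm:valuated}\,(2) with $\varepsilon\coloneqq1/(25m)$.
\end{enumerate}
\end{theorem}

Up to factors polynomial in $n$, the worst-case query complexity under the sum oracle is therefore $\lambda^{\Theta(1)}$ for sampling and counting, and $e^{\Theta(1/\varepsilon)}$ for additive approximation.
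Part~(1) also marks a limit of the program of~\cite{bkyy,barasz,oki}.
Valuated matroid intersection is tractable, but only if its two summands can be told apart.

The proof of rapid mixing has two parts.
The first is a transport inequality on a doubled ground set, derived from the signature of Lorentzian polynomials~\cite{bh}.
We credit this use of the signature to the work on counting common bases~\cite{openai,chenliu} and claim no novelty for it; we give a complete proof of the version we need.
The inequality involves pairs of different sets, one for each matroid, whose weights a restricted oracle cannot evaluate.
The second part eliminates these pairs in favor of single insertions and deletions.
We know~\cite{openai,chenliu} only in outline, but to our knowledge neither treats restricted oracles or the single-site chain.

Theorem~\ref{thm:main} is the matroid counterpart of~\cite{js}, not of~\cite{jsv}.
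We do not obtain an FPRAS for common bases under the common independence oracle when $N_{\kmax-1}/N_{\kmax}$ is superpolynomial.

\subsection{Organization}
After the preliminaries in Section~\ref{sec:prelim}, we prove the transport inequality in Section~\ref{sec:transport}.
Section~\ref{sec:algorithm} analyzes the Markov chain and proves Theorems~\ref{thm:main} and~\ref{thm:valuated}.
Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
We write $S+v\coloneqq S\cup\{v\}$ and $S-v\coloneqq S\setminus\{v\}$, whether or not $v\in S$.
For $g\colon2^V\to\R$, let $\nabla_vg(S)\coloneqq g(S)-g(S-v)$, which is zero if $v\notin S$.
Logarithms are natural, and $e^{-\infty}\coloneqq0$.

\paragraph{Valuations.}
A function $h\colon2^V\to\R\cup\{-\infty\}$ that is not identically $-\infty$ is \emph{\Mn-concave} if, for all $X,Y\subseteq V$ and $x\in X\setminus Y$,
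\[
h(X)+h(Y)\le\max\Bigl\{h(X-x)+h(Y+x),\ \max_{y\in Y\setminus X}\bigl(h(X-x+y)+h(Y+x-y)\bigr)\Bigr\}.
\]
Taking $Y=\emptyset$ shows that every valuation satisfies
\begin{equation}\label{eq:marginal}
h(X)\le h(X-x)+h(\{x\})\qquad(x\in X\subseteq V).
\end{equation}
We use the following standard facts (see~\cite{murota,murota16}).
The class is closed under positive scaling, adding a modular function, fixing elements in or out, and the reflection $S\mapsto h(V\setminus S)$.
It is also closed under the convolution $S\mapsto\max_{X\subseteq S}(h(X)+h'(S\setminus X))$.
It contains the indicator function of the independent sets of a matroid.
Given an edge-weighted bipartite graph with $V$ as one side, it contains the \emph{assignment valuation}, which maps $S$ to the maximum weight of a matching that covers no vertex of $V\setminus S$.

\paragraph{Lorentzian polynomials.}
Lorentzian polynomials form a class of homogeneous polynomials with nonnegative coefficients, in which we include zero.
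We need only the following properties.

\begin{proposition}[{Br\"and\'en--Huh~\cite[Theorems 2.16, 2.30, 3.14, Corollaries 2.11, 2.32]{bh}}]\label{prop:bh}
\leavevmode
\begin{enumerate}
\item If $h$ is \Mn-concave and $N\ge n$ is an integer, the following polynomial is Lorentzian:
\[
p_{h,N}(x,t)\coloneqq\sum_{S\subseteq V}e^{h(S)}\,\frac{t^{N-|S|}}{(N-|S|)!}\prod_{v\in S}x_v .
\]
\item Products of Lorentzian polynomials, and their derivatives in nonnegative directions, are Lorentzian.
\item The Hessian of a Lorentzian polynomial at a nonnegative point has at most one positive eigenvalue.
\end{enumerate}
\end{proposition}

Having at most one positive eigenvalue is preserved under limits and under taking principal submatrices.
If a symmetric matrix $H$ has this property and $p^\top Hp>0$, then $\xi^\top Hp=0$ implies $\xi^\top H\xi\le0$.

\paragraph{Computational model and Markov chains.}
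Oracle calls and real arithmetic, including exponentiation, have unit cost.
Randomized estimation and optimization algorithms are required to succeed, within the stated time, with probability at least $2/3$.
The Dirichlet form of a reversible chain $P$ with stationary distribution $\mu$ is $\cE_P(g)\coloneqq\frac12\sum_{S,S'}\mu(S)P(S,S')(g(S)-g(S'))^2$.
Its spectral gap is the largest $\gamma$ such that $\gamma\Var_\mu(g)\le\cE_P(g)$ for all $g$.
If $P$ has no negative eigenvalue, the total variation distance from $\mu$ after $t$ steps from $S$ is at most $\mu(S)^{-1/2}e^{-\gamma t}$ (see~\cite{lp}).

\section{A Transport Inequality}\label{sec:transport}

Throughout this section, $f_1$ and $f_2$ are finite-valued \Mn-concave functions on $2^V$.
We put $u_i\coloneqq e^{f_i}$ and $u\coloneqq u_1u_2$.

\subsection{The Doubled Ground Set}

Introduce two \emph{labels} $x_v,y_v$ for each $v\in V$.
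For a set $R$ of labels, define
\[
W(R)\coloneqq u_1(\{v\mid x_v\in R\})\;u_2(\{v\mid y_v\notin R\})>0 .
\]
A \emph{transversal} of $U\subseteq V$ consists of exactly one of $x_v,y_v$ for each $v\in U$.
We identify it with the set $J\subseteq U$ of those $v$ for which $x_v$ is chosen.
A transversal of $V$ then has weight $u(J)$.
A set $R$ of labels \emph{avoids} $U$ if it contains no label of an element of $U$.
For such $R$, let
\[
Z_U(R)\coloneqq\sum_{\tau\text{ transversal of }U}W(R\cup\tau).
\]

\begin{lemma}\label{lem:signature}
Let $R$ and $A$ be disjoint sets of labels that avoid $U$.
The matrix $H\in\R^{A\times A}$ with zero diagonal and $H_{ab}\coloneqq Z_U(R+a+b)$ for $a\ne b$ has at most one positive eigenvalue.
\end{lemma}

\begin{proof}
Let $f_2^*(S)\coloneqq f_2(V\setminus S)$, and regard the labels as variables.
Consider the polynomial
\[
(N!/N^N)^2\,p_{f_1,N}(x,t)\,p_{f_2^*,N}(y,s).
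\]
Apply $\partial_a$ for each $a\in R$, and $\partial_{x_v}+\partial_{y_v}$ for each $v\in U$.
By Proposition~\ref{prop:bh}, the Hessian of the result at $x=y=0$, $s=t=N$ has at most one positive eigenvalue.
Its principal submatrix on $A$ has zero diagonal, since the polynomial has degree at most one in each label.
Its $(a,b)$ entry is the sum defining $Z_U(R+a+b)$, with each term multiplied by two factors of the form $N!/((N-k)!\,N^k)$ with $0\le k\le n$.
These factors tend to $1$ as $N\to\infty$, so the submatrix tends to $H$.
\end{proof}

\subsection{Splitting One Element at a Time}

Let $R$ and $T$ be disjoint sets of labels that avoid $U$.
Call $\theta\in\R^T$ \emph{balanced} if $\sum_{t\in T}\theta_tZ_U(R+t)=0$.
For a real function $\varphi$ on the transversals of $U$ and for $j\in U$, define
\begin{align*}
\Lambda&\coloneqq\sum_{\tau}\varphi(\tau)\sum_{t\in T}\theta_t\,W(R\cup\tau+t),\\
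Q_j&\coloneqq-\sum_{\{t,t'\}\subseteq T,\ t\ne t'}\theta_t\theta_{t'}\,Z_{U-j}(R+t+t'),\\
\cE_j&\coloneqq\sum_{\tau'}W(R\cup\tau'+x_j+y_j)\,\bigl(\varphi(\tau'+x_j)-\varphi(\tau'+y_j)\bigr)^2 .
\end{align*}
Here $\tau$ and $\tau'$ range over the transversals of $U$ and $U-j$, respectively, and the sum in $Q_j$ is over unordered pairs.
One may view $\theta$ as prescribing demands on the cube of transversals.
The next lemma says that these demands can be routed with energy at most $\sum_jQ_j$.

\begin{lemma}\label{lem:transport}
If $\theta$ is balanced, then $2\Lambda\le\sum_{j\in U}(Q_j+\cE_j)$.
\end{lemma}

\begin{proof}
We use induction on $|U|$.
If $U=\emptyset$, then $\Lambda=0$ by balance.
Otherwise, fix $j\in U$ and put $U'\coloneqq U-j$ and
\[
c\coloneqq Z_{U'}(R+x_j+y_j)>0,\qquad
\delta\coloneqq\sum_{t\in T}\theta_tZ_{U'}(R+x_j+t)=-\sum_{t\in T}\theta_tZ_{U'}(R+y_j+t).
\]
The last equality is the balance condition.

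Let $H$ be the matrix of Lemma~\ref{lem:signature} for $R$, $U'$, and $A=T+x_j+y_j$.
Let $p$ be the incidence vector of $\{x_j,y_j\}$.
Let $\xi$ extend $\theta$ by $\xi_{x_j}\coloneqq\delta/c$ and $\xi_{y_j}\coloneqq-\delta/c$.
Then $p^\top Hp=2c>0$ and $\xi^\top Hp=0$.
Hence $0\ge\xi^\top H\xi=-2Q_j+4\delta^2/c-2\delta^2/c$, that is,
\begin{equation}\label{eq:cross}
\delta^2/c\le Q_j .
\end{equation}

We form two instances on $U'$.
The first has the sets $R+x_j$ and $T+y_j$, extends $\theta$ by $\theta_{y_j}\coloneqq-\delta/c$, and uses the function $\varphi(\,\cdot+x_j)$.
The second has the sets $R+y_j$ and $T+x_j$, extends $\theta$ by $\theta_{x_j}\coloneqq\delta/c$, and uses $\varphi(\,\cdot+y_j)$.
Both are balanced.
We mark their quantities by superscripts $x$ and $y$.

For $k\in U'$, we have $\cE_k^x+\cE_k^y=\cE_k$.
We also have $Q_k^x+Q_k^y=Q_k$.
Indeed, the pairs inside $T$ contribute $Q_k$ in total.
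The pairs containing the new label contribute
\[
\frac\delta c\sum_{t\in T}\theta_tZ_{U'-k}(R+x_j+y_j+t)
\]
to $Q_k^x$, and the negative of this quantity to $Q_k^y$.
Finally, by $2ab\le a^2+b^2$ and~\eqref{eq:cross},
\[
2(\Lambda-\Lambda^x-\Lambda^y)
=\sum_{\tau'}W(R\cup\tau'+x_j+y_j)\cdot\frac{2\delta}{c}\bigl(\varphi(\tau'+x_j)-\varphi(\tau'+y_j)\bigr)
\le\frac{\delta^2}{c}+\cE_j\le Q_j+\cE_j .
\]
Adding the inductive bounds for the two instances proves the lemma.
\end{proof}

\subsection{Conditioning on One Element}

For $\lambda\ge1$, call the pair $(f_1,f_2)$ \emph{$\lambda$-bounded} if
\begin{equation}\label{eq:bounded}
u_i(S+v)\le\sqrt\lambda\,u_i(S)\qquad(i\in\{1,2\},\ S\subseteq V,\ v\in V).
\end{equation}
Fix $r\in V$ and put $U\coloneqq V-r$.
Let $Z_0\coloneqq\sum_{J\subseteq U}u(J)$ and $Z_1\coloneqq\sum_{J\subseteq U}u(J+r)$.
Write $\E_0$ and $\E_1$ for expectation over $J\subseteq U$ with probabilities $u(J)/Z_0$ and $u(J+r)/Z_1$, respectively.
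For $J\subseteq U$ and $j\in J+r$, let
\[
c(J,j)\coloneqq u_1(J)\,u_2\bigl((J+r)-j\bigr).
\]

\begin{lemma}\label{lem:one}
If $(f_1,f_2)$ is $\lambda$-bounded, every $\varphi\colon2^U\to\R$ satisfies
\[
(\E_1\varphi-\E_0\varphi)^2\le\frac{n\lambda}{Z_1}\sum_{J\subseteq U}\sum_{j\in J}c(J,j)\bigl(\varphi(J)-\varphi(J-j)\bigr)^2 .
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:transport} with $R=\emptyset$, $T=\{x_r,y_r\}$, $\theta_{x_r}=1/Z_1$, and $\theta_{y_r}=-1/Z_0$.
Then $\theta$ is balanced, $\Lambda=\E_1\varphi-\E_0\varphi$, and $\sum_j\cE_j$ is the double sum in the statement.
By~\eqref{eq:bounded},
\[
Q_j=\frac1{Z_0Z_1}\sum_{J\subseteq U-j}u_1(J+r)\,u_2(J+j)\le\frac{\lambda}{Z_1}.
\]
Replacing $\varphi$ by $\alpha\varphi$ gives $2\alpha\Lambda\le n\lambda/Z_1+\alpha^2\sum_j\cE_j$ for all $\alpha\in\R$.
Optimizing over $\alpha$ proves the claim.
\end{proof}

\section{The Algorithm}\label{sec:algorithm}

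\subsection{Algorithm Description}

Algorithm~\ref{alg:glauber} is the Glauber dynamics for $\mu$.
Each step needs one new value of $f$.
For the indicators of two matroids, it is the chain described in the introduction.
Its transition matrix is an average of conditional expectation operators.
It is therefore reversible with respect to $\mu$ and has no negative eigenvalue.

\begin{algorithm}[h]
\caption{Glauber dynamics}\label{alg:glauber}
\begin{algorithmic}[1]
\Require an oracle for $f=f_1+f_2$ and a number $t$ of steps
\State $S\gets\emptyset$
\For{$t$ steps}
\State Choose $v\in V$ uniformly at random
\State With probability $e^{f(S+v)}/(e^{f(S+v)}+e^{f(S-v)})$ set $S\gets S+v$; otherwise set $S\gets S-v$
\EndFor
\State \Return $S$
\end{algorithmic}
\end{algorithm}

\subsection{Correctness}

For $g\colon2^V\to\R$, define
\[
D(g)\coloneqq\sum_{S\subseteq V}\sum_{v\in S}u(S)\,(\nabla_vg(S))^2 .
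\]
Up to a factor $O(n\lambda)$ and normalization, this is the Dirichlet form of the chain.

Lemma~\ref{lem:one} cannot be used with $\varphi=g$.
The reason is that $c(J,j)$ may be large while $u(J)$ is arbitrarily small, so the flow passes through sets that the chain almost never visits.
We replace each such set by a suitable subset.

\begin{lemma}\label{lem:local}
Let $(f_1,f_2)$ be finite-valued and $\lambda$-bounded, and let $r\in V$.
For $g\colon2^V\to\R$, put $\Delta\coloneqq\E_1g(J+r)-\E_0g(J)$.
Then
\[
\frac{Z_0Z_1}{Z_0+Z_1}\,\Delta^2\le36\,n^3\lambda^3D(g).
\]
\end{lemma}

\begin{proof}
For $J\subseteq U$, we have $c(J,r)=u(J)$.
By~\eqref{eq:bounded},
\begin{equation}\label{eq:c}
c(J,j)\le\lambda\,u(J-j)\qquad(j\in J+r).
\end{equation}
Choose $j^*=j^*(J)\in J+r$ maximizing $c(J,\cdot)$, and define
\[
\varphi(J)\coloneqq g(J-j^*),\qquad
L\coloneqq\sum_{J\subseteq U}\sum_{j\in J+r}c(J,j)\bigl(g(J-j)-\varphi(J)\bigr)^2 .
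\]

We first bound $L$.
For $j\ne j^*$, we have $g(J-j)-\varphi(J)=\nabla_{j^*}g(J-j)-\nabla_jg(J-j^*)$.
Using $c(J,j)\le c(J,j^*)$ and~\eqref{eq:c}, the corresponding term of $L$ is at most
\[
2\lambda\,u(J-j)\bigl(\nabla_{j^*}g(J-j)\bigr)^2+2\lambda\,u(J-j^*)\bigl(\nabla_jg(J-j^*)\bigr)^2 .
\]
The terms belonging to a fixed $J$ thus sum to at most $2\lambda\sum_{a\in J+r}u(J-a)\sum_{v\in V}(\nabla_vg(J-a))^2$.
Each $S\subseteq U$ equals $J-a$ for at most $n$ pairs $(J,a)$ with $a\in J+r$.
Therefore,
\begin{equation}\label{eq:L}
L\le2n\lambda D(g).
\end{equation}

Next, for $j\in J$, write $\varphi(J)-\varphi(J-j)=(\varphi(J)-g(J-j))+(g(J-j)-\varphi(J-j))$.
By~\eqref{eq:c}, the double sum in Lemma~\ref{lem:one} is at most
\[
2\sum_{J\subseteq U}\sum_{j\in J}c(J,j)\bigl(\varphi(J)-g(J-j)\bigr)^2
+2n\lambda\sum_{S\subseteq U}u(S)\bigl(g(S)-\varphi(S)\bigr)^2 .
\]
The first sum consists of the terms of $L$ with $j\ne r$, and the second of those with $j=r$.
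The total is thus at most $2n\lambda L$, and Lemma~\ref{lem:one} gives
\[
(\E_1\varphi-\E_0\varphi)^2\le2n^2\lambda^2L/Z_1 .
\]
Jensen's inequality and $u(J+r)\le\lambda u(J)$ give
\begin{gather*}
\bigl(\E_1[g(J+r)-g(J)]\bigr)^2\le D(g)/Z_1,\\
\bigl(\E_1[g(J)-\varphi(J)]\bigr)^2\le\lambda L/Z_1,\qquad
\bigl(\E_0[\varphi(J)-g(J)]\bigr)^2\le L/Z_0 .
\end{gather*}
The four differences just bounded add up to $\Delta$.
Since $Z_0Z_1/(Z_0+Z_1)\le\min\{Z_0,Z_1\}$, we obtain from~\eqref{eq:L}
\[
\sqrt{\frac{Z_0Z_1}{Z_0+Z_1}}\;|\Delta|
\le\sqrt{D(g)}+\bigl(\sqrt2\,n\lambda+\sqrt\lambda+1\bigr)\sqrt L
\le(3+2\sqrt2)(n\lambda)^{3/2}\sqrt{D(g)} .
\]
As $3+2\sqrt2<6$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:poincare}
Let $f_1,f_2$ be valuations, let $u\coloneqq e^{f_1+f_2}$, and define $Z,\mu,\lambda$ by~\eqref{eq:gibbs}.
Every $g\colon2^V\to\R$ satisfies
\begin{equation}\label{eq:poincare}
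Z\Var_\mu(g)\le36\,n^4\lambda^3D(g).
\end{equation}
\end{lemma}

\begin{proof}
We first prove~\eqref{eq:poincare} for any finite-valued $\lambda$-bounded pair.
Order $V=\{v_1,\dots,v_n\}$.
For each $k$ and each $\sigma\subseteq\{v_1,\dots,v_{k-1}\}$, consider the functions $f_i(\sigma\cup\cdot\,)$ and $g(\sigma\cup\cdot\,)$ on subsets of $\{v_k,\dots,v_n\}$, with $r=v_k$.
This pair is again \Mn-concave and $\lambda$-bounded.
Let $Z_0^{k,\sigma}$, $Z_1^{k,\sigma}$, and $\Delta^{k,\sigma}$ be the quantities of Lemma~\ref{lem:local} for it.
Revealing the elements in order, the law of total variance gives
\[
Z\Var_\mu(g)=\sum_{k=1}^n\sum_\sigma\frac{Z_0^{k,\sigma}Z_1^{k,\sigma}}{Z_0^{k,\sigma}+Z_1^{k,\sigma}}\,(\Delta^{k,\sigma})^2 .
\]
For fixed $k$, the forms $D$ belonging to different $\sigma$ consist of disjoint sets of terms of $D(g)$.
Lemma~\ref{lem:local} therefore yields~\eqref{eq:poincare}.

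Now let $f_1,f_2$ be arbitrary valuations.
Adding a modular function to $f_1$ and subtracting it from $f_2$ leaves $f$ unchanged.
We may thus assume $f_i(\{v\})\le\frac12\log\lambda$ for all $i$ and $v$.
For $M\ge0$, define
\[
f_i^M(S)\coloneqq\max_{X\subseteq S}\bigl(f_i(X)-M|S\setminus X|\bigr).
\]
This convolution is a finite-valued valuation with $f_i^M(\{v\})\le\frac12\log\lambda$.
By~\eqref{eq:marginal}, the pair $(f_1^M,f_2^M)$ is $\lambda$-bounded, so it satisfies~\eqref{eq:poincare}.
As $M\to\infty$, the weights $e^{f_i^M}$ tend to $e^{f_i}$.
Both sides of~\eqref{eq:poincare} are continuous in the weights, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:valuated}]
By~\eqref{eq:marginal}, we have $u(S)\le\lambda u(S-v)$.
Hence, if $u(S)>0$ and $v\in S$, the chain moves from $S$ to $S-v$ with probability at least $1/(n(1+\lambda))$.
It follows that $\cE_P(g)\ge D(g)/(2n\lambda Z)$, and Lemma~\ref{lem:poincare} gives the bound on the spectral gap.

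Since $u(S)\le\lambda^{|S|}$, we have $\mu(\emptyset)\ge(1+\lambda)^{-n}$.
The output of Algorithm~\ref{alg:glauber} is therefore within distance $\varepsilon$ of $\mu$ whenever
\begin{equation}\label{eq:mixing}
t\ge72\,n^5\lambda^4\bigl(n\log(1+\lambda)+\log(1/\varepsilon)\bigr).
\end{equation}

To approximate $Z$, we use the usual reduction from counting to sampling~\cite{jvv}.
Let $Z^{(k)}$ be the sum of $u(S)$ over $S\subseteq\{v_1,\dots,v_k\}$, so that $Z^{(0)}=1$ and $Z^{(n)}=Z$.
The ratio $Z^{(k-1)}/Z^{(k)}$ is the probability that $v_k\notin S$ in the instance restricted to $\{v_1,\dots,v_k\}$, and it is at least $1/(1+\lambda)$.
By Hoeffding's inequality, $\poly(n,\lambda,1/\varepsilon)$ samples estimate all $n$ ratios with relative error $\varepsilon/(4n)$.
The reciprocal of their product is the required estimate.
This proves~(1).

For~(2), sample within distance $1/20$ from the distribution defined by $(2/\varepsilon)f$, whose parameter $\lambda$ is at most $e^{2/\varepsilon}$.
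Under this distribution, the sets with $f(S)<\max f-\varepsilon n$ have total probability at most $2^ne^{-2n}<0.28$.
\end{proof}

We are now ready to prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f_1,f_2$ be the indicators of the two matroids, so that $\lambda=1$.
The mixing bound is~\eqref{eq:mixing}, and (1) follows from Theorem~\ref{thm:valuated}.

For~(2), we follow the method of~\cite{js}.
Apply $\prod_{v\in V}(\partial_{x_v}+\partial_{y_v})$ to $p_{f_1,n}(x,t)\,p_{f_2^*,n}(y,s)$, where $f_2^*(S)=f_2(V\setminus S)$.
At $x=y=0$, the result equals $\sum_kN_kt^{n-k}s^k/((n-k)!\,k!)$.
For $0<k<n$, apply $\partial_t^{n-k-1}\partial_s^{k-1}$ as well.
The Hessian in $(t,s)$ is then $\bigl(\begin{smallmatrix}N_{k-1}&N_k\\N_k&N_{k+1}\end{smallmatrix}\bigr)$, so Proposition~\ref{prop:bh} gives $N_k^2\ge N_{k-1}N_{k+1}$.
Thus $\rho_k\coloneqq N_{k-1}/N_k$ is nondecreasing for $1\le k\le\kmax$, and $1/n\le\rho_k\le2^n$.
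Moreover,
\[
\rho_k^{\kmax-k+1}\le\rho_k\rho_{k+1}\cdots\rho_{\kmax}=N_{k-1}/N_{\kmax}\le n^k,
\]
which gives $\rho_k\le n^{1/\eta}$ for $k\le(1-\eta)\kmax$.

For $z>0$, give each common independent set $S$ the weight $z^{|S|}$.
Theorem~\ref{thm:valuated} applies with $\lambda\le\max\{1,z\}$.
Let $Z(z)$ be the total weight, and let $\pi(z)=N_kz^k/Z(z)$ be the probability of size $k$.
If $\rho_k\le z\le(1+1/n)\rho_k$, monotonicity of the ratios gives $N_iz^i\le eN_kz^k$ for all $i$.
In this case $\pi(z)\ge1/(e(n+1))$.

Try $z=(1+1/n)^i/n$ for $i=0,1,\dots$.
For each $z$, estimate $\pi(z)$ by sampling within additive error $\varepsilon/(20(n+1))$, and stop once the estimate is at least $1/(4(n+1))$.
With high probability, the search stops within $O(n^2)$ rounds at some $z\le2\rho_k$, and the last estimate has relative error at most $\varepsilon/4$.
Estimating $Z(z)$ with relative error $\varepsilon/4$ then yields the required approximation of $N_k=\pi(z)Z(z)z^{-k}$.
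\end{proof}

\section{Lower Bounds}\label{sec:lower}

We build two assignment valuations from a chain of gadgets, and hide one bit in each gadget by exchanging its roles in the two valuations.
As long as both optimal matchings use a gadget in the same way, the sum does not reveal its bit.

\subsection{The Instances}

Let $V$ consist of $m$ disjoint pairs, numbered $1,\dots,m$, and let $s_0,\dots,s_m$ be \emph{slots}.
Each element of pair $j$ has a \emph{left edge} to $s_{j-1}$ and a \emph{right edge} to $s_j$.
A \emph{selection} is a subset of $V$ containing exactly one element of each pair.

Fix a selection $P$ and an integer $\gamma$ with $0\le\gamma\le m$.
We put two weightings on this bipartite graph.
The weight of an edge is the value of its slot minus a penalty, as follows.
\begin{center}
\begin{tabular}{c|ccc|l}
weighting & $s_0$ & $s_1,\dots,s_{m-1}$ & $s_m$ & penalty $2$ on the left edge of $v$ if\\\hline
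1 & $3m+\gamma$ & $6m$ & $3m-\gamma$ & $v\notin P$\\
2 & $3m-\gamma$ & $6m$ & $3m+\gamma$ & $v\in P$
\end{tabular}
\end{center}
There are no other penalties.
Let $a_1,a_2$ be the resulting assignment valuations.
Define $f_i(S)\coloneqq a_i(S)-3m|S|$ and $f^{P,\gamma}\coloneqq f_1+f_2$.
Note that $f^{P,\gamma}(\{v\})\le6m$ for all $v$.

\begin{lemma}\label{lem:hidden}
The function $f^0\coloneqq f^{P,0}$ does not depend on $P$.
Its maximum is $6m(m-1)$, and every selection attains it.
Moreover,
\[
f^{P,\gamma}(S)=
\begin{cases}
f^0(S)+2\max\{0,\gamma-|S\setminus P|\}&\text{if $S$ is a selection},\\
f^0(S)&\text{otherwise}.
\end{cases}
\]
\end{lemma}

\begin{proof}
A \emph{run} of $S$ is a maximal interval $\{i,\dots,j\}$ of pairs that meet $S$.
It uses the slots $s_{i-1},\dots,s_j$.
Different runs use disjoint slots, so $a_1(S)+a_2(S)$ is a sum of contributions of the runs.
We use three facts: the total penalty of a matching is at most $2m$; every slot has value between $2m$ and $6m$; and the two values of a slot have a sum independent of $\gamma$.
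Fix a run and put $\ell\coloneqq j-i+1$.

\emph{Case 1: $S$ contains both elements of some pair in the run.}
Let $k$ be the first such pair.
We can cover all $\ell+1$ slots as follows.
Pairs $i,\dots,k-1$ use left edges, pair $k$ uses both of its slots with its unpenalized element on the left, and each later pair uses one right edge.
Every matching that covers all slots sends pairs $i,\dots,k-1$ to the left, and leaving a slot uncovered loses at least $2m$.
Our matching is thus optimal for each weighting.
Each of the elements of $S$ in pairs $i,\dots,k-1$ is penalized in exactly one weighting.
The contribution is therefore the sum of the slot values in both weightings minus $2(k-i)$.

In the remaining cases, the run has exactly $\ell$ elements of $S$, so some slot stays uncovered.

\emph{Case 2: $j<m$.}
The slot $s_{i-1}$ has the smallest value in the run, and right edges carry no penalty.
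Using all right edges is optimal for both weightings, and the contribution is $12m\ell$.

\emph{Case 3: $j=m$ and $i>1$.}
Using all left edges gives weight at least $6m\ell-2m$.
Any other matching misses one of $s_{i-1},\dots,s_{m-1}$ and has weight at most $6m(\ell-1)+4m$.
Using all left edges is thus optimal for both weightings, and the contribution is $12m\ell-2\ell$.

\emph{Case 4: $i=1$ and $j=m$.}
This happens exactly when $S$ is a selection.
A matching that misses one of $s_1,\dots,s_{m-1}$, or misses both $s_0$ and $s_m$, has weight at most $6m(m-1)$.
It suffices to compare using all right edges with using all left edges.
With $d\coloneqq|S\setminus P|$, we obtain
\begin{align*}
a_1(S)&=6m(m-1)+\max\{3m-\gamma,\ 3m+\gamma-2d\},\\
a_2(S)&=6m(m-1)+3m+\gamma .
\end{align*}
Hence $f^{P,\gamma}(S)=6m(m-1)+2\max\{0,\gamma-d\}$.

The contributions in Cases 1--3 depend on neither $P$ nor $\gamma$.
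This proves the formula and shows that $f^0$ is independent of $P$.
Finally, let $\gamma=0$.
After subtracting $3m$ per element, each of $s_1,\dots,s_{m-1}$ contributes at most $3m$ to $f_i$, and the two end slots contribute at most $0$.
Thus $f^0\le6m(m-1)$.
\end{proof}

\subsection{Proof of the Lower Bounds}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Choose the selection $P$ uniformly at random.
Let $\cB$ be the family of selections $S$ with $|S\setminus P|<\gamma$.
A fixed set belongs to $\cB$ with probability at most $p$, where we may take $p=2^{-m}$ for $\gamma=1$.
By Hoeffding's inequality, we may take $p=e^{-m/8}$ for $\gamma=\lceil m/4\rceil$.

Fix the random bits of an algorithm that makes at most $q$ queries.
By Lemma~\ref{lem:hidden}, its runs on $f^0$ and $f^{P,\gamma}$ coincide unless the run on $f^0$ queries a member of $\cB$.
The run on $f^0$ is independent of $P$.
Hence the two outputs differ with probability at most $qp$, and the output on $f^{P,\gamma}$ lies in $\cB$ with probability at most $(q+1)p$.
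The same holds after both functions are multiplied by a positive constant.

For~(1), take $\gamma=1$.
Then $\cB=\{P\}$, and $P$ is the unique maximizer.
Hence $(q+1)2^{-m}\ge2/3$.

For~(2), take $\gamma=\lceil m/4\rceil$ and use $4f^{P,\gamma}$, for which $\lambda\le e^{24m}$.
Let $K\coloneqq e^{4\max f^0}$.
The weight of $P$ is at least $e^{2m}K\ge6\cdot4^mK$, since $m\ge3$.
The total weight outside $\cB$ is at most $4^mK$, and so is the value of $Z$ for $4f^0$.
Thus $\mu(\cB)\ge6/7$, and a sampler must output a member of $\cB$ with probability more than $1/2$.
The values of $Z$ for $4f^{P,\gamma}$ and $4f^0$ differ by a factor of at least $6$, so an estimator must give different outputs with probability at least $1/3$.
In both cases, $q=\Omega(e^{m/8})=\Omega(\lambda_0^{1/192})$.

For~(3), take the same $\gamma$ and use $f^{P,\gamma}/(6m)$, whose singleton values are at most $1$.
Every set outside $\cB$ falls short of the maximum by at least $2\gamma/(6m)\ge1/12>\varepsilon n$.
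The output must therefore lie in $\cB$, which gives $q=\Omega(e^{m/8})=\Omega(e^{1/(200\varepsilon)})$.
\end{proof}

\end{document}
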